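\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{lmodern,mathrsfs,amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbf C}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\renewcommand{\P}{{\mathbf P}}
\newcommand{\sE}{{\mathscr E}}
\newcommand{\sM}{{\mathscr M}}
\newcommand{\sN}{{\mathscr N}}
\newcommand{\sO}{{\mathscr O}}
\newcommand{\sQ}{{\mathscr Q}}
\newcommand{\sU}{{\mathscr U}}
\newcommand{\sV}{{\mathscr V}}
\newcommand{\sW}{{\mathscr W}}
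\newcommand{\sX}{{\mathscr X}}
\newcommand{\ci}{\mathscr{C}^{\infty}}
\newcommand{\alg}{{\mathrm{alg}}}
\newcommand{\cl}{{\mathrm{cl}}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\db}{\bar\partial}
\renewcommand{\emptyset}{\varnothing}

\title[A Tsen--Lang theorem with real points]{A Tsen--Lang theorem with real points and the real integral Hodge conjecture for cycles of higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a family of complete intersections of multidegree $(d_1,\dots,d_c)$ in $\P^n$, with smooth total space, over a smooth projective real variety of dimension~$r$. When $n\geq 2\sum(4d_i)^r$, we prove that every $\ci$ section over the real locus is a limit of algebraic sections, subject to one necessary condition on a line bundle. The bound is optimal up to a factor depending only on~$r$. For smooth real complete intersections in this range, we deduce that the mod~$2$ homology of the real locus is algebraic up to degree~$r$, and we compute the defect of the real integral Hodge conjecture for cycles of every dimension $k\leq r$. It vanishes for $k\leq 4$.
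\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective variety of dimension $k+p$ over~$\R$, and let $G=\Gal(\C/\R)$. A $k$-cycle on $X$ has a Borel--Haefliger class in $H_k(X(\R),\Z/2\Z)$, and these classes form a subgroup $H_k^\alg(X(\R),\Z/2\Z)$. To study it, Benoist and Wittenberg \cite{BW1,BW2} consider the equivariant cycle class map
\begin{equation*}
\cl:\CH_k(X)\to H^{2p}_G(X(\C),\Z(p))_0,
\end{equation*}
where the subscript refers to a topological condition along $X(\R)$. The \emph{real integral Hodge conjecture for $k$-cycles} on $X$ is the statement that the image contains all the Hodge classes of the target.

For $k=1$, they asked whether this holds for rationally connected varieties. The question is tied to the approximation of sections of fibrations over real curves \cite{BW3}. Wu \cite{Wu} has recently solved both problems, building on work of Gournay \cite{Gou} and of Du, Guo and Xie \cite{DGX}. These methods are specific to bases of dimension~$1$.

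Over a base $B$ of dimension~$r$, the model is the Tsen--Lang theorem: if $B$ is a complex variety, forms of degrees $d_1,\dots,d_c$ in $n+1$ variables have a common nontrivial zero over $\C(B)$ as soon as $n\geq\sum d_i^r$. Lang \cite{Lan} conjectured the analogue for real varieties $B$ without real points, and Beraldo \cite{Ber} has just proved it. When $B$ has real points, there are topological obstructions along $B(\R)$. The question is then whether a $\ci$ solution over $B(\R)$ can be approximated by algebraic ones. It is this question that governs $H_r^\alg$. For $r\geq 2$, the answers we are aware of concern targets that are at least unirational, such as homogeneous spaces, and maps already known to be homotopic to regular ones (see \cite{BK}).

We answer it in a range that differs from that of Tsen and Lang by a constant factor. Throughout, $c\geq 1$ and $d_1,\dots,d_c\geq 2$. We write $\eta$ for the hyperplane class in $H^1(\P^n(\R),\Z/2\Z)$ and for its pull-backs.

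\begin{thmintro}[see Theorem~\ref{thm:sections}]\label{th:A}
Let $B$ be a smooth projective variety of dimension $r\geq 1$ over~$\R$. Let $\sX\subset B\times\P^n_\R$ be a smooth complete intersection of divisors of relative degrees $d_1,\dots,d_c$, with $n\geq 2\sum_i(4d_i)^r$. A $\ci$ section $u:B(\R)\to\sX(\R)$ is a limit, in the $\ci$ topology, of rational sections of $\sX\to B$ regular along $B(\R)$ if and only if $u^*\eta\in H^1_\alg(B(\R),\Z/2\Z)$.
\end{thmintro}

In particular, such a $\ci$ section forces the generic fibre to have an $\R(B)$-point. This conclusion fails when $c\leq n<\sum_i d_i^r$ (Proposition~\ref{prop:optimal}), so the bound is optimal up to the factor $2\cdot 4^r$. We do not know how to remove this factor. When $r=1$, or when $B(\R)=\emptyset$, the theorems of Wu and of Beraldo are sharper than Theorem~\ref{th:A}; we use neither of them.

Our applications to cycles are the next two theorems.

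\begin{thmintro}[see Theorem~\ref{thm:homology}]\label{th:B}
Let $X\subset\P^n_\R$ be a smooth complete intersection of multidegree $(d_1,\dots,d_c)$. Let $k\geq 1$ be such that $n\geq 2\sum_i(4d_i)^k$. Then
\[
H_k^\alg(X(\R),\Z/2\Z)=H_k(X(\R),\Z/2\Z),
\]
and every closed $\ci$ submanifold of $X(\R)$ of dimension~$k$ can be approximated by real loci of subvarieties of $X$ that are smooth along their real points.
\end{thmintro}

\begin{thmintro}[see Theorem~\ref{thm:ihc}]\label{th:C}
Let $X$ and $k$ be as in Theorem~\ref{th:B}. Let $\ell$ be the largest integer such that $\eta^\ell\neq 0$ on $X(\R)$, with $\ell=-1$ if $X(\R)=\emptyset$. The cokernel of $\cl:\CH_k(X)\to H^{2p}_G(X(\C),\Z(p))_0$ is isomorphic to $(\Z/2\Z)^J$, where
\[
J=\{j \text{ odd}\ ;\ 0<j<k-\ell \text{ and } j+1 \text{ is not a power of } 2\}.
\]
Thus the real integral Hodge conjecture holds for $k$-cycles on $X$ if and only if $k\leq\ell+5$.
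\end{thmintro}

In this range, the conjecture is therefore true for $k\leq 4$, for $k=5$ if $X(\R)\neq\emptyset$, and for all $k$ if $X$ has odd degree. The remaining failures come from a Wu relation in the sense of \cite{BW4}. Failures on anisotropic quadrics were known (\cite[Example~2.5]{BW1}, \cite{Yag}). Note that the real loci covered by Theorem~\ref{th:B} are topologically arbitrary in low degrees, already for quartics (Example~\ref{ex:tube}).

Here is how we prove Theorem~\ref{th:A}. After a modification away from $B(\R)$, there is a finite map $t:B\to(\P^1)^r$ sending $B(\R)$ to the unit torus. We look for a solution close to
\[
\sum_{\alpha}v_\alpha\,\big(\exp(-\varepsilon\|\alpha\|_2^2/2)\,t^{\alpha}\big)^N,
\]
where $\alpha$ ranges over a large cube in $\Z^r$, where $N\gg0$, and where $v_0$ is close to the given section. As in Viro's patchworking \cite{Vir}, only the vertices of one unit cube matter at any point of $B(\C)$. The equations then decouple into systems of $O(\sum d_i^r)$ equations, one for each~$v_\alpha$. The main point is that $v_\alpha$ need only be holomorphic near a set of real dimension~$r$, on which continuous functions are limits of holomorphic ones. These systems can therefore be solved by topology. We do so in \S\ref{sec:config}, using a dimension count that goes back to Birch \cite{Bir} and is familiar from the study of linear spaces on hypersurfaces \cite{HMP,Sta}. In \S\ref{sec:patch}, we remove the remaining error, which is exponentially small, by H\"ormander's estimates and Newton's method.

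The precise approximation statement and its first consequences are in \S\ref{sec:sections}. Among them is a version of Pfister's theorem on sums of squares for arbitrary nonsingular forms (Corollary~\ref{cor:pfister}). Theorems~\ref{th:B} and~\ref{th:C} are proved in \S\ref{sec:cycles}.

\bigskip
\emph{Notation.}
Smooth varieties are equidimensional but need not be geometrically connected. We write $|\cdot|$ for the supremum norm on~$\R^r$. A $q$-connected space is nonempty. For equivariant cohomology, we follow \cite[\S1]{BW1}. We set
\begin{equation*}
\nu=\sum_{i=1}^c\big((4d_i-1)^r+(2d_i-1)^r+1\big)+r(3^r+1).
\end{equation*}
As $r(3^r+2)-1\leq 8^r/2$, one has $\nu+r-1\leq 2\sum_i(4d_i)^r$.

\section{Approximation of sections}\label{sec:sections}

\subsection{Main result}\label{subsec:main}

Let $B$ be a smooth projective variety of dimension $r\geq1$ over~$\R$. Let $\sV$ be a vector bundle and $\sM_1,\dots,\sM_c$ be line bundles on~$B$. Let $F=(F_1,\dots,F_c)$, with $F_i\in H^0(B,\mathrm{Sym}^{d_i}\sV^\vee\otimes\sM_i)$. We write $dF$ for the differential of $F$ along the fibres of~$\sV$. A zero $v\in\sV_b$ of $F$ is \emph{singular} if $dF(v)$ has rank $<c$.

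\begin{thm}\label{thm:main}
Assume that for every $b\in B(\C)$, the singular zeros of $F$ have codimension $\geq\nu$ in~$\sV_b$. Let $\sigma$ be a $\ci$ section of $\sV(\R)\to B(\R)$ whose values are nonsingular zeros of~$F$, and let $\sU$ be a neighbourhood of $\sigma$ in the space of $\ci$ sections. Then there exist
\begin{enumerate}[(i)]
\item a birational morphism $B'\to B$ of smooth projective varieties which is an isomorphism above a neighbourhood of $B(\R)$,
\item a line bundle $L$ on $B'$ and a section $e$ of $L^{\otimes2}$ with no real zero,
\item a nowhere vanishing section $x\in H^0(B',\sV\otimes L^{\otimes2})$,
\end{enumerate}
such that $F(x)=0$ and $(x/e)|_{B(\R)}\in\sU$.
\end{thm}

The proof begins in \S\ref{subsec:torus} and ends in \S\ref{sec:patch}. We first draw consequences.

\begin{thm}\label{thm:sections}
Let $\sX\subset B\times\P^n_\R$ be the zero scheme of sections $F_i$ of $\sM_i\boxtimes\sO(d_i)$. Assume that $\sX$ is smooth of codimension~$c$ and that $n\geq2\sum_i(4d_i)^r$. A $\ci$ section $u:B(\R)\to\sX(\R)$ is a $\ci$ limit of rational sections regular along $B(\R)$ if and only if $u^*\eta\in H^1_\alg(B(\R),\Z/2\Z)$.
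\end{thm}

\begin{proof}
The condition is necessary, since sections close to $u$ are homotopic to~$u$. Conversely, if it holds, there is a line bundle $A$ on $B$ with $A(\R)\simeq u^*\sO(1)(\R)$. Then $u$ is given by a nowhere vanishing $\ci$ section $\sigma$ of $\sV=A^{\oplus(n+1)}$, on which $F_i$ is a form with values in $\sM_i\otimes A^{\otimes d_i}$. The projection $\sX\to B$ is submersive along any $\ci$ section, so the values of $\sigma$ are nonsingular zeros.

Let $b\in B(\C)$, and let $\sQ$ be the cokernel of the Jacobian map $T_{\P^n}\to\bigoplus_i\sO(d_i)$ on the fibre~$\sX_b$. As $\sX$ is smooth, $\sQ$ is generated by the $r$ derivatives of $F$ in the directions of~$B$. The tautological bundle on $\P(\sQ)\subset\P(\bigoplus_i\sO(d_i))$ is thus ample and generated by $r$ sections. Hence the support of $\sQ$ has dimension $\leq r-1$. The singular zeros of $F$ in $\sV_b$ therefore have codimension $\geq n+1-r\geq\nu$, and Theorem~\ref{thm:main} applies.
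\end{proof}

For $F=\sum x_j^2$, the next statement is, up to the constant, a form of Pfister's theorem \cite{Pfi} on Hilbert's 17th problem.

\begin{cor}\label{cor:pfister}
Let $F$ be a nonsingular real form of degree $d\geq2$ in $n\geq2(4d)^r$ variables which takes a positive value. Every positive regular function $f$ on $B(\R)$ equals $F(g_1,\dots,g_n)$ for some regular functions $g_j$ on $B(\R)$.
\end{cor}

\begin{proof}
Write $f=a/b^d$, where $b$ is a section, with no real zero, of a line bundle~$A$, and $a\in H^0(B,A^{\otimes d})$. Choose $z\in\R^n$ with $F(z)=1$. The singular zeros of the form $F(x_1,\dots,x_n)-ax_0^d$ on $A^{\oplus n}\oplus\sO_B$ satisfy $x_1=\dots=x_n=0$. Apply Theorem~\ref{thm:main} to $\sigma=(bf^{1/d}z,1)$ and set $g_j=x_j/(bx_0)$.
\end{proof}

\begin{prop}\label{prop:optimal}
If $c\leq n<\sum_id_i^r$, there is a smooth complete intersection $\sX\subset\P^r_\R\times\P^n_\R$ of relative multidegree $(d_1,\dots,d_c)$ which has a $\ci$ section $u$ over $\P^r(\R)$ with $u^*\eta=0$, but no rational section.
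\end{prop}

\begin{proof}
The $c$ forms $\sum_{a\in\{0,\dots,d_i-1\}^r}t^ax_{i,a}^{d_i}$ involve $\sum_id_i^r$ variables. They have no common nontrivial zero over $\C(t_1,\dots,t_r)$, as one sees from leading monomials. Keep $n+1$ of the variables and homogenise to a large even degree $2q$ in~$t$. Among all systems of bidegrees $(2q,d_i)$, those with a nonzero solution in forms of a given degree in $t$ form a Zariski closed subset, which is proper by this example.

Now multiply a constant system having a nonsingular real zero by $(t_0^2+\dots+t_r^2)^q$. By the implicit function theorem, all nearby real systems admit a $\ci$ section close to a constant. The theorems of Baire and Bertini provide one that defines a smooth complete intersection and avoids the countably many closed subsets above.
\end{proof}

\subsection{A torus fibration}\label{subsec:torus}

We now start the proof of Theorem~\ref{thm:main}. Let $Y=(\P^1_\R)^r$.

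\begin{lem}\label{lem:finite}
There exist $B'\to B$ as in Theorem~\ref{thm:main}~(i) and a finite flat morphism $\pi:B'\to Y$.
\end{lem}

\begin{proof}
Let $A$ be the $2r$-th power of a very ample line bundle on~$B$. Choose $r$ general real pencils of sections of $A$, within the nonempty Euclidean open set of pencils with no real base point. Let $B'\subset B\times Y$ be the incidence variety. By Bertini's theorem, it is smooth and birational to~$B$.

Vanishing on a given subvariety of positive dimension imposes at least $2r+1$ conditions on sections of~$A$. Hence the $r$-tuples of sections with infinitely many common zeros have codimension $>r$. As $\dim Y=r$, general pencils contain no such tuple. Thus $\pi$ is finite, and it is flat since $B'$ and $Y$ are smooth.
\end{proof}

From now on, we replace $B$ with~$B'$. We choose coordinates $t_1,\dots,t_r$ on $Y_\C$ in which complex conjugation reads $t_j\mapsto1/\bar t_j$. Let $K=[-\infty,+\infty]^r$, with the distance $\max_j|\tanh\rho_j-\tanh\rho'_j|$. Set
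\[
\Log=(\log|t_j|)_j:Y(\C)\to K,\qquad\lambda=\Log\circ\pi,\qquad T_\rho=\lambda^{-1}(\rho).
\]
Each $T_\rho$ is a compact semi-algebraic set of dimension $\leq r$. Conjugation exchanges $T_\rho$ and $T_{-\rho}$, and its fixed locus on $T_0$ is $B(\R)$.

\begin{lem}\label{lem:holomorphic}
Let $\sW$ be a vector bundle on~$B$. Let $\Phi:\sV\to\sW$ be a fibre-preserving holomorphic map, defined above a neighbourhood of~$T_\rho$. Let $s$ be a continuous section of $\sV$ over $T_\rho$ such that $\Phi(s)=0$ and $d\Phi(s)$ is surjective.
\begin{enumerate}[(i)]
\item The section $s$ is a uniform limit on $T_\rho$ of holomorphic solutions of $\Phi=0$ defined near~$T_\rho$.
\item Suppose that $\rho=0$, that $\Phi$ and $s$ are $G$-equivariant and that $s|_{B(\R)}$ is real-analytic. Then these solutions can be chosen equivariant and convergent to $s$ in the $\ci$ topology on $B(\R)$.
\end{enumerate}
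\end{lem}

\begin{proof}
Suppose first that $\sW=0$. For $t\in S=\Log^{-1}(\rho)$, choose a holomorphic section $s_t$ of $\sV$ near $\pi^{-1}(t)$ that agrees with $s$ on this finite set. View it as a local section of the vector bundle $\pi_*\sV$. A fine partition of unity on $S$ combines the $s_t$ into a $\ci$ section $\hat s$ of $\pi_*\sV$ over~$S$. Its image by the evaluation map $\pi^*\pi_*\sV\to\sV$ is close to $s$ on~$T_\rho$.

Now $S$ is a product of circles and points. It lies in an affine toric open subset of $Y_\C$ whose regular functions are dense in $\ci(S)$, and on which $\pi_*\sV$ is a direct summand of a trivial bundle. So $\hat s$ is a $\ci$ limit of algebraic sections, which proves~(i). For~(ii), take $s_t$ to be the holomorphic extension of $s|_{B(\R)}$ near the real points of $\pi^{-1}(t)$. The evaluation of $\hat s$ then equals $s$ on $B(\R)$. It remains to average the approximations under~$G$.

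In general, the case just treated provides a holomorphic linear map $R:\sW\to\sV$ near $T_\rho$, equivariant in case~(ii), which is close to a continuous right inverse of $d\Phi(s)$. For $w$ near $s(T_\rho)$, the equation $\Phi(w+Rz)=0$ has a unique small solution $z=z(w)$, holomorphic in~$w$. We compose the above approximations with $w\mapsto w+Rz(w)$.
\end{proof}

\section{Cubical configurations}\label{sec:config}

\subsection{Free configurations}

The goal of \S\ref{sec:config} is Proposition~\ref{prop:config}, which provides the coefficients~$v_\alpha$. We need some notation to state it.

Subdivide $\R^r$ into unit cubes with vertices in $\Z^r$, and let $\tau(\xi)$ be the smallest face containing $\xi\in\R^r$. A tuple of points of $\Z^r$ is \emph{small} if its entries lie in a common unit cube, that is, if they are at mutual distances $\leq1$. The points that occur in some small $q$-tuple with sum $\gamma\in\Z^r$ are exactly the vertices of $\tau(\gamma/q)$.

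We also write $F_i$ for the symmetric multilinear form attached to~$F_i$. Given vectors $v_\alpha\in\sV_b$ and $\mu,\kappa\in\Z^r$, we set
\begin{align*}
\Phi_{i,\mu}(v)&=\sum F_i(v_{\alpha_1},\dots,v_{\alpha_{d_i}})\in\sM_{i,b},\\
\Psi_{i,\kappa}(v)&=d_i\sum F_i(v_{\alpha_1},\dots,v_{\alpha_{d_i-1}},-)\in\sV_b^\vee\otimes\sM_{i,b}.
\end{align*}
The sums range over the small ordered tuples with sum $\mu$ and $\kappa$, respectively. We call $\Phi_{i,\mu}=0$ an \emph{equation of the face} $\tau(\mu/d_i)$. The equations of all the faces of a unit cube $Q$ express that $\sum_{\alpha\in Q}v_\alpha t^\alpha$ is a zero of $F$ for every~$t$.

For $\alpha\in\Z^r$, define $\Phi^\alpha_{i,\mu}$ and $\Psi^\alpha_{i,\kappa}$ by keeping, in each sum, only the tuples in which $\alpha$ occurs most often. The following observation results from the definitions.

\begin{lem}\label{lem:differential}
Let $\alpha$ be a vertex of $\tau(\mu/d_i)$. As a function of $v_\alpha$, the polynomial $\Phi^\alpha_{i,\mu}$ is homogeneous of positive degree, and the other terms of $\Phi_{i,\mu}$ have lower degree. The differentials of $\Phi_{i,\mu}$ and $\Phi^\alpha_{i,\mu}$ with respect to $v_\alpha$ are $\Psi_{i,\mu-\alpha}$ and $\Psi^\alpha_{i,\mu-\alpha}$.\qed
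\end{lem}

Let $m\geq3$ and $P=\{-m,\dots,m\}^r$. For $\beta\in P$, let $\St(\beta)=\{\alpha\in P\,;\,|\alpha-\beta|\leq1\}$. Let $I(\beta)$ be the set of pairs $(i,\kappa)$ such that $\kappa/(d_i-1)$ lies in the convex hull of $\St(\beta)$. It has at most $\sum_i(2d_i-1)^r$ elements.

\begin{defn}
A family $(v_\alpha)_{\alpha\in\St(\beta)}$ in $\sV_b$ is \emph{free at $\beta$} if each of the two families of linear forms $(\Psi_{i,\kappa}(v))_{(i,\kappa)\in I(\beta)}$ and $(\Psi^\beta_{i,\kappa}(v))_{(i,\kappa)\in I(\beta)}$ is linearly independent.
\end{defn}

Set $\varepsilon=m^{-1/2}$. For $\alpha\in P$, let $C_\alpha\subset K$ be the product of the intervals $[\varepsilon(\alpha_j-\frac12),\varepsilon(\alpha_j+\frac12)]$, where the outer endpoint is replaced with $\pm\infty$ if $\alpha_j=\pm m$. These cells cover~$K$, and their diameters tend to $0$ uniformly as $m\to\infty$. We call a family of local sections $(v_\alpha)$ of $\sV$ \emph{equivariant} if $v_{-\alpha}$ is the conjugate of~$v_\alpha$.

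\begin{prop}\label{prop:config}
For $m$ large enough, there is an equivariant family $(v_\alpha)_{\alpha\in P}$ of holomorphic sections of $\sV$ on open subsets of $B(\C)$ such that:
\begin{enumerate}[(i)]
\item for every $\beta\in P$, in a neighbourhood of $\lambda^{-1}(C_\beta)$, the sections $(v_\alpha)_{\alpha\in\St(\beta)}$ are defined, are free at~$\beta$, and satisfy the equations of all faces with vertices in $\St(\beta)$;
\item $v_0|_{B(\R)}$ lies in the interior of~$\sU$.
\end{enumerate}
\end{prop}

We prove it in \S\ref{subsec:proofconfig}, after some preparation.

\subsection{Three lemmas}

\begin{lem}\label{lem:codim}
For $b\in B(\C)$ and $\beta\in P$, the families that are not free at $\beta$ have codimension $\geq\nu-c+1-\sum_i(2d_i-1)^r$ in $\sV_b^{\St(\beta)}$.
\end{lem}

\begin{proof}
Let $V^*\subset\sV_b$ be the cone on which $dF$ has rank $<c$. Its intersection with $\{F=0\}$ has codimension $\geq\nu$, so $V^*$ has codimension $\geq\nu-c$.

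Fix a nonzero vector $a\in\C^{I(\beta)}$ and let $Z_a=\{v\,;\,\sum a_{i,\kappa}\Psi_{i,\kappa}(v)=0\}$. Let $d$ be the largest $d_i$ such that some $a_{i,\kappa}$ is nonzero. Keeping only the terms with $d_i=d$ defines a cone~$Z'_a$. It contains the asymptotic cone of $Z_a$, so $\dim Z_a\leq\dim Z'_a$.

On the linear subspace $\{v_\alpha=u_\alpha w\,;\,w\in\sV_b\}$, where the $u_\alpha$ are fixed scalars, the equation of $Z'_a$ reads
\[
\sum_{d_i=d}\Big(\sum_\kappa a_{i,\kappa}\,p_\kappa(u)\Big)dF_i(w)=0.
\]
Here $p_\kappa(u)=\sum u_{\alpha_1}\cdots u_{\alpha_{d-1}}$, summed over the small tuples with sum~$\kappa$. The $p_\kappa$ are nonzero and have no monomial in common. For general $u$, the coefficients of the $dF_i(w)$ are therefore not all zero, and the equation forces $w\in V^*$. Cutting a cone by a linear subspace cannot increase its codimension. Hence $Z'_a$ and $Z_a$ have codimension $\geq\nu-c$.

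Letting $a$ vary in projective space gives the bound for the forms $\Psi_{i,\kappa}$. The same argument applies to the $\Psi^\beta_{i,\kappa}$.
\end{proof}

\begin{lem}\label{lem:connected}
Let $E$ be a complex vector space of dimension $>q+r$. Let $\Phi,\Phi':E\to\C^q$ be polynomial maps such that $\Phi'_j$ is homogeneous of degree $\delta_j\geq1$ and $\deg(\Phi_j-\Phi'_j)<\delta_j$. Let $\Sigma\subset E$ be a closed algebraic subset of codimension $>q+r$ outside which $\Phi$ and $\Phi'$ are submersions. Then $Z=\Phi^{-1}(0)\setminus\Sigma$ is $(r-1)$-connected.
\end{lem}

\begin{proof}
Let $A=a+A_0$ be a general affine subspace of dimension $q+r$. It avoids $\Sigma$ and is transverse to~$Z$. The critical locus of $\Phi'$ is a cone contained in~$\Sigma$, so it meets $A_0$ at most at the origin. By Bertini's theorem, $Z_0=\Phi'^{-1}(0)\cap A_0$ is a complete intersection cone of dimension~$r$, smooth away from the origin.

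The varieties $Z_s=\{w\in A_0\,;\,s^{\delta_j}\Phi_j(a+w/s)=0\text{ for all }j\}$ form a deformation of~$Z_0$. For $s\neq0$, they are smooth and isomorphic to $Z\cap A$. For small~$s$, they are transverse to the unit sphere. As $Z_s=R\cdot Z_{s/R}$, they are then transverse to all spheres of radius $R\geq1$. So $Z\cap A$ has the homotopy type of the Milnor fibre of~$Z_0$, which is $(r-1)$-connected by Hamm's theorem \cite{Ham}. Finally, the pair $(Z,Z\cap A)$ is $r$-connected, by the Lefschetz theorem for general linear sections of smooth quasi-projective varieties (\cite{HL}, \cite[Part~II, \S1.2]{GM}).
\end{proof}

\begin{lem}\label{lem:lifting}
Let $Z\to T$ be the restriction of a submersion of manifolds above a compact polyhedron $T$ of dimension $\leq r$. Assume that its fibres are $(r-1)$-connected. Then any continuous section over a subpolyhedron extends to~$T$. If $G$ acts compatibly on $Z$ and simplicially on~$T$, any equivariant section over $T^G$ extends to an equivariant section over~$T$.
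\end{lem}

\begin{proof}
The fibres of a submersion form a lower semicontinuous and equi-locally contractible family. The first assertion is thus a case of Michael's selection theorem \cite[Theorem~1.2]{Mic}. For the second, subdivide $T$ and apply the first to one simplex in each free orbit, by increasing dimension.
\end{proof}

\subsection{Admissible families}\label{subsec:admissible}

We shall choose the $v_\alpha$ in a number of rounds that does not depend on~$m$. To this end, fix a colouring of $\Z^r$ by a finite ordered set with the following properties:
\begin{itemize}
\item opposite points have the same colour;
\item distinct points at distance $\leq2$ have distinct colours, unless they are opposite;
\item the origin alone has the first colour, and each of the next colours is carried by a single pair $\pm\alpha$ with $|\alpha|=1$, until these pairs are exhausted.
\end{itemize}
Such a colouring exists because the relevant graph on $\Z^r/{\pm1}$ has bounded degree. The vertices of a face have distinct colours. We \emph{assign} the equations of each face with vertices in $P$ to its vertex of highest colour, and we let $n_\alpha$ be the number of equations assigned to~$\alpha$. If $\Phi_{i,\mu}$ is assigned to a point of $\St(\beta)$, then $|\mu-d_i\beta|<2d_i$. Hence
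\begin{equation}\label{eq:budget}
\sum_{\alpha\in\St(\beta)}(n_\alpha+r)<M,\qquad\text{where }M=\sum_i(4d_i-1)^r+r3^r+1.
\end{equation}

Let $\overline\sV=\P(\sV\oplus\sO_B)$ be the projective completion of~$\sV$. Let $\sN_\beta$ be the Zariski closure, in the fibre power $\overline\sV{}^{\St(\beta)}$ over $B_\C$, of the set of families that are not free at~$\beta$. By Lemma~\ref{lem:codim}, it has codimension $\geq M+r$. All of its fibres over $B(\C)$ therefore have codimension $\geq M$.

Let $v=(v_\alpha)_{\alpha\in S}$ be a family in $\sV_b$ indexed by a subset $S\subset P$. Its \emph{margin at $\beta$} is the codimension, in $\overline\sV{}_b^{\St(\beta)\setminus S}$, of the fibre of $\sN_\beta$ above $(v_\alpha)_{\alpha\in S\cap\St(\beta)}$. It is $+\infty$ if this fibre is empty. By properness, a lower bound on the margin is a Zariski open condition on $(b,v)$.

\begin{defn}
The family $v$ is \emph{admissible at $\beta$} if it satisfies the equations of the faces with vertices in $S\cap\St(\beta)$, and if its margin at $\beta$ is at least
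\begin{equation}\label{eq:threshold}
M-\sum_{\alpha\in S\cap\St(\beta)}(n_\alpha+r).
\end{equation}
\end{defn}

The empty family is admissible. By \eqref{eq:budget}, a family whose margin is at least \eqref{eq:threshold} can be completed to a family that is free at~$\beta$. In particular it is free at $\beta$ if $\St(\beta)\subset S$.

\begin{lem}\label{lem:vertex}
Let $\alpha\in P\setminus S$. Assume that $S\cap\St(\alpha)$ consists of the points of $\St(\alpha)$ of colour lower than that of~$\alpha$, and that $v$ is admissible at all $\beta\in\St(\alpha)$. Let $Z\subset\sV_b$ be the set of values of $v_\alpha$ for which the extended family is admissible at all $\beta\in\St(\alpha)$.

Then $Z=\Phi^{-1}(0)\setminus\Sigma$, where $\Phi$ is the system of $n_\alpha$ equations assigned to $\alpha$ and where $\Sigma$ is a closed algebraic subset of codimension $>n_\alpha+r$ outside which $\Phi$ is a submersion. Moreover, $Z$ is $(r-1)$-connected.
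\end{lem}

\begin{proof}
Let $\Sigma$ be the closed set of values of $v_\alpha$ for which the margin condition fails at some $\beta\in\St(\alpha)$. Clearly $Z=\Phi^{-1}(0)\setminus\Sigma$. Let $M_\beta$ denote the number \eqref{eq:threshold} for~$S$. If the new margin at $\beta$ were less than $M_\beta-n_\alpha-r$ along a subvariety of $\sV_b$ of codimension $\leq n_\alpha+r$, the margin of $v$ would be less than~$M_\beta$. So $\Sigma$ has codimension $>n_\alpha+r$.

If $v_\alpha\notin\Sigma$, the extended family has a completion that is free at~$\alpha$. By Lemma~\ref{lem:differential}, both $\Phi$ and the system $\Phi'$ of the corresponding $\Phi^\alpha_{i,\mu}$ are then submersive at~$v_\alpha$. As $\dim\sV_b\geq\nu>n_\alpha+r$, Lemma~\ref{lem:connected} applies.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:config}}\label{subsec:proofconfig}

We construct the $v_\alpha$ by increasing colour, in three steps. The first two do not depend on~$m$. We fix a $G$-equivariant semi-algebraic triangulation of~$T_0$.

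\begin{Step}\label{step:origin}
There is an equivariant holomorphic section $v_0$ near $T_0$, admissible at all~$\beta$, such that $v_0|_{B(\R)}$ lies in the interior of~$\sU$.
\end{Step}

\begin{proof}
The equations assigned to the origin are $F(v_0)=0$. Apply Lemma~\ref{lem:vertex} with $S=\emptyset$ at each point of~$T_0$. The real points of the sets $\Sigma$ cut out a closed semi-algebraic subset of codimension $>r$ in the manifold of nonsingular real zeros of~$F$, which is submersive over $B(\R)$. By transversality, we may perturb $\sigma$ inside this manifold so that it avoids this subset and is real-analytic. By Lemma~\ref{lem:lifting}, it extends to an equivariant section over $T_0$ with values in the sets~$Z$. Lemma~\ref{lem:holomorphic}~(ii) now gives~$v_0$, since the margin conditions are open.
\end{proof}

\begin{Step}\label{step:centre}
The section $v_0$ extends to an equivariant family $(v_\alpha)_{|\alpha|\leq1}$ of holomorphic sections near $T_0$ which is admissible at all~$\beta$.
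\end{Step}

\begin{proof}
We add the pairs $\pm\alpha$ one after the other. For $b\in T_0$, let $Z_b^+$ and $Z_b^-$ be the sets given by Lemma~\ref{lem:vertex} for $\alpha$ and for~$-\alpha$. No face contains both $\alpha$ and~$-\alpha$. The dimension count in the proof of Lemma~\ref{lem:vertex} shows that the pairs $(v_\alpha,v_{-\alpha})$ violating a margin condition form a closed algebraic subset $\Sigma_b\subset\sV_b^2$ of codimension $>2n_\alpha+2r$. The pairs in $Z_b=(Z_b^+\times Z_b^-)\setminus\Sigma_b$ are admissible, and $Z_b$ is $(r-1)$-connected.

If $b$ is real, the locus $Z_b^G$ of conjugate pairs is the complement, in $Z_b^+$, of a closed semi-algebraic subset of real codimension $>2r$. It is therefore $(r-1)$-connected as well. Lemma~\ref{lem:lifting} yields a section of the $Z_b^G$ over $B(\R)$, and then an equivariant section of the $Z_b$ over~$T_0$. We approximate its first component by Lemma~\ref{lem:holomorphic}~(i) to obtain $v_\alpha$, and we let $v_{-\alpha}$ be its conjugate.
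\end{proof}

Write $\Omega(\rho,\delta)\subset B(\C)$ for the inverse image by $\lambda$ of the open ball of $K$ with centre $\rho$ and radius~$\delta$.

\begin{Step}\label{step:colours}
For every colour $j$, there exist $\delta>0$ and a finite set $\mathscr F$ of local holomorphic sections of $\sV$ with the following property. For all large~$m$, there is an equivariant family of elements $v_\alpha\in\mathscr F$, indexed by the points of $P$ of colour $\leq j$, such that for every $\beta\in P$, those with $\alpha\in\St(\beta)$ are defined and admissible at $\beta$ on $\Omega(\varepsilon\beta,\delta)$.
\end{Step}

\begin{proof}
For the colours treated so far, this holds because $\varepsilon\beta\to0$ when $|\beta|\leq2$. Assume it for some colour, and let us prove it for the next one. We only consider values of $m$ so large that $\varepsilon\alpha$ and $\varepsilon\beta$ are at distance $<\delta/2$ in $K$ whenever $|\alpha-\beta|\leq1$.

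Let $\alpha\in P$ have the new colour. The \emph{type} of $(m,\alpha)$ is the translate by $-\alpha$ of the set of points of $P$ at distance $\leq3$ from~$\alpha$, each labelled with its colour and with the element of $\mathscr F$ already attached to it, if any. There are finitely many types. The conditions that $v_\alpha$ must satisfy for the extended family to be admissible at all $\beta\in\St(\alpha)$ depend only on the type.

Fix a type, and let $K'\subset K$ be the closure of the set of points $\varepsilon\alpha$, for $(m,\alpha)$ of this type. Any $\rho\in K'$ is at distance $<\delta/2$ from such a point. The hypotheses of Lemma~\ref{lem:vertex} thus hold near~$T_\rho$. By Lemmas~\ref{lem:vertex}, \ref{lem:lifting} and~\ref{lem:holomorphic}~(i), there are $\delta_\rho>0$ and a holomorphic section $w_\rho$ on $\Omega(\rho,2\delta_\rho)$ that satisfies the required conditions there. Cover $K'$ by finitely many balls with centre $\rho$ and radius~$\delta_\rho$.

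Do this for each type. Add the finitely many sections $w_\rho$ and their conjugates to~$\mathscr F$, and let $\delta'$ be the minimum of $\delta$ and of the numbers $\delta_\rho/2$. Given $m$, pick one point $\alpha$ in each pair of opposite points of the new colour. Pick a ball, in the cover attached to its type, that contains $\varepsilon\alpha$. Set $v_\alpha=w_\rho$ for the centre $\rho$ of this ball, and let $v_{-\alpha}$ be its conjugate. For large~$m$, one has $\Omega(\varepsilon\beta,\delta')\subset\Omega(\rho,2\delta_\rho)$ for all $\beta\in\St(\alpha)$. As $|\alpha|\geq2$, no set $\St(\beta)$ contains two points of the new colour, so these choices do not interact. The assertion therefore holds with~$\delta'$.
\end{proof}

Apply Step~\ref{step:colours} to the last colour, and take $m$ so large that the cells $C_\beta$ have diameter $<\delta$. This proves Proposition~\ref{prop:config}.\qed

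\section{Patchworking}\label{sec:patch}

In this section, we complete the proof of Theorem~\ref{thm:main}. We fix $m$ and $(v_\alpha)_{\alpha\in P}$ as in Proposition~\ref{prop:config}.

\subsection{Monomials and estimates}

Let $\partial Y$ be the divisor on which some $t_j$ is $0$ or~$\infty$. It is defined over $\R$ and has no real point. The line bundle $H=\sO_Y(m\,\partial Y)$ is the square of $\sO_Y(m,\dots,m)$. We also write $H$ for its pull-back to~$B$. The sections of $H^{\otimes q}$ on $Y_\C$ are the Laurent polynomials with exponents $|\gamma|\leq qm$. For $\alpha\in P$, set
\[
e_\alpha=\exp\big(-\varepsilon(\alpha_1^2+\dots+\alpha_r^2)/2\big)\,t^\alpha\in H^0(Y_\C,H).
\]
Conjugation exchanges $e_\alpha$ and $e_{-\alpha}$. We endow $H$ with the continuous metric for which $\max_\alpha|e_\alpha|=1$ at every point. Then $|e_\alpha|=1$ exactly above~$C_\alpha$. All other bundles receive fixed $G$-invariant Hermitian metrics, and $\|\cdot\|$ is the supremum norm.

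On the vertices of a unit cube, $\alpha_1^2+\dots+\alpha_r^2$ agrees with an affine function. So the product $e_{\alpha_1}\cdots e_{\alpha_q}$ over a small tuple depends only on $q$ and on its sum~$\gamma$. We denote it by~$e_{q,\gamma}$. We shall use three facts.
\begin{enumerate}[(a)]
\item If the tuple is not small, then $\|e_{\alpha_1}\cdots e_{\alpha_q}\|<1$, since two of the cells $C_{\alpha_j}$ are disjoint.
\item If $|\gamma/q-\beta|\leq1/2$, then $|e_{q,\gamma}|\leq|e_\beta|^{q/2}$, since $\gamma$ is the sum of a small tuple in which at least half of the entries equal~$\beta$.
\item If $f=\sum c_\gamma e_{q,\gamma}$, then $|c_\gamma|\leq\|f\|$. This is Cauchy's inequality on a torus $\Log^{-1}(\rho)$, $\rho\in\R^r$, on which $|e_{q,\gamma}|=1$.
\end{enumerate}

\begin{lem}\label{lem:dbar}
Let $\sE$ be a holomorphic vector bundle on $B(\C)$ or on $Y(\C)$, and let $\delta>0$. There is a constant $C$ such that, for large~$q$, every smooth $\db$-closed $(0,1)$-form $\varphi$ with values in $\sE\otimes H^{\otimes q}$ equals $\db u$ for some $u$ with $\|u\|\leq C\exp(\delta q)\|\varphi\|$.
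\end{lem}

\begin{proof}
Our metric is the uniform limit, as $k\to\infty$, of the smooth semipositive metrics defined by $\sum_\alpha|e_\alpha|^{2k}=1$. As $H$ is ample, it is within a factor $\exp(\pm\delta/4)$ of a smooth metric with positive curvature. For the latter and for large~$q$, the H\"ormander--Nakano theorem \cite[Ch.~VIII, \S6]{Dem} gives a solution whose $L^2$ norm is at most that of~$\varphi$. We pass to supremum norms by the interior elliptic estimate, applied on finitely many balls on which $H$ has a holomorphic frame of norm between $\exp(-\delta/4)$ and $\exp(\delta/4)$.
\end{proof}

Fix $a\geq0$ such that each vector bundle $\pi_*\sM_i\otimes H^{\otimes a}$ on $Y$ is generated by finitely many global sections $h_{i,j}\in H^0(B,\sM_i\otimes H^{\otimes a})$.

\begin{lem}\label{lem:expansion}
Let $\delta>0$. There is a constant $C$ such that, for large~$q$, every section $g\in H^0(B_\C,\sM_i\otimes H^{\otimes q})$ can be written as $\sum_{j,\gamma}c_{j,\gamma}\,h_{i,j}\,e_{q-a,\gamma}$, with $\sum|c_{j,\gamma}|\leq C\exp(\delta q)\|g\|$.
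\end{lem}

\begin{proof}
View $g$ as a section of $\pi_*\sM_i\otimes H^{\otimes q}$. Its coordinates in a local frame of $\pi_*\sM_i$ are bounded by a constant times the supremum of $g$ above a slightly larger open set. Using small open sets, we see that its norm on $Y(\C)$ is $O(\exp(\delta q/3)\|g\|)$. Lift it by a fixed $\ci$ splitting of the surjection $\bigoplus_j\sO_Y\to\pi_*\sM_i\otimes H^{\otimes a}$, and make the lift holomorphic by applying Lemma~\ref{lem:dbar} to the kernel. This gives $g=\sum_jh_{i,j}f_j$ with $\|f_j\|=O(\exp(2\delta q/3)\|g\|)$. We conclude by~(c), as there are $O(q^r)$ monomials.
\end{proof}

\begin{lem}\label{lem:factor}
Let $d\geq2$, let $N$ be large and let $|\gamma|\leq(dN-a)m$. One can write
\[
e_{dN-a,\gamma}=z\,e_{d-1,\kappa}^N\,e_{N-a,\gamma'}
\]
with $0<z\leq\exp(\varepsilon ar)$, in such a way that $|\kappa/(d-1)-\beta|\leq1$ and $|\gamma'/(N-a)-\beta|\leq1/2$ for some $\beta\in P$.
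\end{lem}

\begin{proof}
We may treat the coordinates separately and assume, by symmetry, that $r=1$ and $\gamma\geq0$. Write $\gamma=(dN-a)k+Nl+j$ with $0\leq k<m$, $0\leq l\leq d-1$ and $-a\leq j\leq N-a$. Set $\kappa=(d-1)k+l$ and $\gamma'=(N-a)k+j$. Let $\beta\in\{k,k+1\}$ be nearest to $\gamma'/(N-a)$. If $j\geq0$, then $z=1$. Otherwise $z=(e_k^2/(e_{k-1}e_{k+1}))^{|j|}=\exp(\varepsilon|j|)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\setcounter{Step}{0}

For $\beta\in P$, choose an open neighbourhood $U_\beta$ of $C_\beta$ in $K$ which is a product of intervals, with $U_{-\beta}=-U_\beta$. We take it so small that $\overline U_\beta\cap C_\alpha=\emptyset$ for $\alpha\notin\St(\beta)$ and that Proposition~\ref{prop:config}~(i) holds near $\lambda^{-1}(\overline U_\beta)$. Let $(\chi_\beta)$ be an equivariant family of $\ci$ functions on $B(\C)$, with $\chi_\beta$ supported in $\lambda^{-1}(U_\beta)$ and equal to $1$ near $\lambda^{-1}(C_\beta)$.

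The set $\lambda^{-1}(\overline U_\beta)$ has a basis of Stein neighbourhoods, being finite over a product of closed annuli and discs. By freeness, the map $(\Psi_{i,\kappa}(v)):\sV\to\bigoplus_{I(\beta)}\sM_i$ is surjective near it. It thus has a holomorphic right inverse there, with components $w_{\beta,i,\kappa}:\sM_i\to\sV$.

We view $F$ as a polynomial map between the normed spaces
\[
V_N=H^0(B_\C,\sV\otimes H^{\otimes N})\quad\text{and}\quad W_N=\bigoplus_iH^0(B_\C,\sM_i\otimes H^{\otimes d_iN}).
\]
On bounded sets, its second differential is bounded independently of~$N$. We call a quantity \emph{negligible} if it is $O(\exp(-\theta N))$ for some $\theta>0$, uniformly in all other parameters.

\begin{Step}\label{step:approximate}
There is a bounded sequence of real elements $x_N\in V_N$ such that $F(x_N)$ is negligible and such that, on $\lambda^{-1}(\overline U_\beta)$ and up to negligible terms,
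\begin{equation}\label{eq:local}
x_N=\sum_{\alpha\in\St(\beta)}v_\alpha e_\alpha^N\qquad\text{and}\qquad dF_i(x_N)=\sum_{(i,\kappa)\in I(\beta)}\Psi_{i,\kappa}(v)\,e_{d_i-1,\kappa}^N.
\end{equation}
\end{Step}

\begin{proof}
The smooth section $s=\sum_\alpha\chi_\alpha v_\alpha e_\alpha^N$ is equivariant and bounded. On the support of $1-\chi_\alpha$, the function $|e_\alpha|$ is bounded by a constant $<1$. Hence $\db s$ is negligible. Lemma~\ref{lem:dbar}, with $\delta$ small, and averaging under $G$ give a real $x_N\in V_N$ with $x_N-s$ negligible. The first formula in \eqref{eq:local} follows from the choice of~$U_\beta$.

Now expand $F_i(x_N)$ and $dF_i(x_N)$ multilinearly. By~(a), the tuples that are not small contribute negligible terms. What remains of $F_i(x_N)$ is $\sum_\mu\Phi_{i,\mu}(v)e_{d_i,\mu}^N=0$, and what remains of $dF_i(x_N)$ is the stated sum.
\end{proof}

\begin{Step}\label{step:inverse}
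There is $\theta>0$ with the following property. For every $\delta>0$, all large $N$ and all real $g\in W_N$, there is a real $y\in V_N$ such that
\[
\|y\|\leq\exp(\delta N)\|g\|\quad\text{and}\quad\|dF(x_N)y-g\|\leq\exp((\delta-\theta)N)\|g\|.
\]
\end{Step}

\begin{proof}
Since we can average under~$G$, we may ignore reality. By Lemmas~\ref{lem:expansion} and~\ref{lem:factor}, it suffices to treat an element $g$ whose only nonzero component is
\[
g_i=h_{i,j}\,e_{d_i-1,\kappa}^N\,e_{N-a,\gamma'},\qquad(i,\kappa)\in I(\beta),\quad|\gamma'/(N-a)-\beta|\leq1/2,
\]
and to find a bounded $y$ for which $dF(x_N)y-g$ is negligible.

Let $s=\chi_\beta\,w_{\beta,i,\kappa}(h_{i,j})\,e_{N-a,\gamma'}$. By~(b), the section $e_{N-a,\gamma'}$ is negligible on the support of $1-\chi_\beta$. Hence $\db s$ and $(1-\chi_\beta)g$ are negligible. By \eqref{eq:local} and the definition of $w_{\beta,i,\kappa}$, so is $dF(x_N)s-\chi_\beta g$. Lemma~\ref{lem:dbar} provides $y\in V_N$ with $y-s$ negligible.
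\end{proof}

\begin{Step}\label{step:newton}
For large~$N$, there is a real $x\in V_N$ with $F(x)=0$ and $x-x_N$ negligible.
\end{Step}

\begin{proof}
Decrease $\theta$ so that $\|F(x_N)\|\leq\exp(-\theta N)$ for large~$N$, and take $\delta=\theta/4$. Let $x'$ be real, with $\|x'-x_N\|\leq\exp(-\theta N/2)$ and $\|F(x')\|\leq\exp(-\theta N)$. Let $y$ be given by Step~\ref{step:inverse} for $g=F(x')$. For large~$N$, Taylor's formula gives
\[
\|F(x'-y)\|\leq\|g-dF(x_N)y\|+C\big(\|x'-x_N\|+\|y\|\big)\|y\|\leq\tfrac12\|F(x')\|.
\]
Iterate, starting from~$x_N$. The norms of the corrections sum to at most $2\exp(-3\theta N/4)$. So the iteration can be continued indefinitely, and it converges to the required~$x$.
\end{proof}

On $\lambda^{-1}(C_\beta)$, the composition $dF_1(x)\circ w_{\beta,1,(d_1-1)\beta}$ differs negligibly from $e_\beta^{(d_1-1)N}$, which has norm~$1$. As $dF_1(0)=0$, the section $x$ vanishes nowhere. On a fixed neighbourhood of~$T_0$, all the $e_\alpha^N$ with $\alpha\neq0$ are negligible and $|e_0|=1$. Thus $x/e_0^N$ converges to $v_0$ uniformly on this neighbourhood, hence in the $\ci$ topology on $B(\R)$. Finally, $H^{\otimes N}$ is a square and $e=e_0^N$ has no real zero. Theorem~\ref{thm:main} is proved.\qed

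\section{Algebraic cycles}\label{sec:cycles}

Throughout this section, $X\subset\P^n_\R$ is a smooth complete intersection of multidegree $(d_1,\dots,d_c)$ and $k\geq1$ satisfies $n\geq2\sum_i(4d_i)^k$. We set $D=\dim X$ and $p=D-k$. Note that $D\geq2k+3$.

\subsection{The homology of the real locus}

\begin{thm}\label{thm:homology}
\begin{enumerate}[(i)]
\item Let $B$ be a smooth projective variety of dimension~$k$ over~$\R$. Any $\ci$ map $f:B(\R)\to X(\R)$ such that $f^*\eta$ is algebraic is a $\ci$ limit of regular maps.
\item One has $H_k^\alg(X(\R),\Z/2\Z)=H_k(X(\R),\Z/2\Z)$.
\item The inclusion of any closed $k$-dimensional $\ci$ submanifold of $X(\R)$ is a $\ci$ limit of embeddings whose images are real loci of subvarieties of $X$ smooth along their real points.
\end{enumerate}
\end{thm}

\begin{proof}
Assertion~(i) is Theorem~\ref{thm:sections} for $\sX=B\times X$.

Let $f:M\to X(\R)$ be a $\ci$ map from a closed $k$-manifold. By the Nash--Tognoli theorem, in the form given by Benedetti and Tognoli \cite{BT}, and by resolution of singularities, $M$ is diffeomorphic to the real locus of a smooth projective variety on which $f^*\eta$ is algebraic. Apply~(i) and resolve the indeterminacies, which lie away from the real locus. We find that $f$ is homotopic to the map induced on real points by a morphism from a smooth projective variety to~$X$.

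Thus the unoriented bordism group $MO_k(X(\R))$ consists of algebraic classes. It surjects onto $H_k(X(\R),\Z/2\Z)$ by Thom's theorem, whence~(ii). Benoist \cite[Theorem~0.6]{Ben} has shown that a closed submanifold whose dimension is less than its codimension can be approximated as in~(iii) as soon as its bordism class is algebraic. This gives~(iii).
\end{proof}

\begin{example}\label{ex:tube}
Let $M$ be any closed manifold. Realise it as the real locus of a smooth subvariety of $\P^n_\R$ cut out by quadrics~$q_j$, with $n$ as large as we wish. For small $\epsilon>0$, a general small perturbation of $\sum q_j^2=\epsilon(\sum x_j^2)^2$ is a smooth quartic $X$ whose real locus is a sphere bundle over~$M$ (compare \cite[Example~26.2]{KM}). For large~$n$, Theorem~\ref{thm:homology} applies to~$X$, and $H_k(X(\R),\Z/2\Z)=H_k(M,\Z/2\Z)$.
\end{example}

\subsection{The real integral Hodge conjecture}

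As $H^{2p}(X(\C),\Z)\simeq\Z$, the Hodge condition is vacuous. Recall that $\ell$ is the largest integer with $\eta^\ell\neq0$ on $X(\R)$, or $-1$ if $X(\R)=\emptyset$, and that $J$ is the set of odd $j$ with $0<j<k-\ell$ such that $j+1$ is not a power of~$2$.

\begin{thm}\label{thm:ihc}
The cokernel of $\cl:\CH_k(X)\to H^{2p}_G(X(\C),\Z(p))_0$ is isomorphic to $(\Z/2\Z)^J$.
\end{thm}

We divide the proof into four steps. Let $\omega\in H^1(G,\Z/2\Z)$ be the generator and let $h\in H^2_G(X(\C),\Z/2\Z)$ be the hyperplane class. One has $\Sq^1h=\omega h$ and $h|_{X(\R)}=\eta(\eta+\omega)$. Let $W=(X(\C)\setminus X(\R))/G$. Poincar\'e duality identifies $\Gamma=H_{2k}(W,\Z(k))$ with $H^{2p}_c(W,\Z(p))$, so there is an exact sequence
\begin{equation}\label{eq:localisation}
H^{2p-1}_G(X(\R),\Z(p))\xrightarrow{\partial}\Gamma\to H^{2p}_G(X(\C),\Z(p))\to H^{2p}_G(X(\R),\Z(p)).
\end{equation}
Let $\Gamma_\alg\subset\Gamma$ be the inverse image of $\cl(\CH_k(X))$.

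Let $f:B\to X$ be a morphism, where $B$ is smooth and projective of dimension $k$ and $B(\R)=\emptyset$. As $2k<D$, the map $f(\C)$ can be moved equivariantly off $X(\R)$. The fundamental class of $B(\C)/G$ then defines an element $[f]\in\Gamma$ that lifts $\cl(f_*[B])$.

\setcounter{Step}{0}
\begin{Step}\label{step:reduction}
The cokernel of $\cl$ is $\Gamma/\Gamma_\alg$. The group $\Gamma_\alg$ contains $2\Gamma$, and it is generated by the image of $\partial$ and by the classes~$[f]$.
\end{Step}

\begin{proof}
The restriction to $X(\R)$ of a class in $H^{2p}_G(X(\C),\Z(p))_0$ is determined by its component in $H^p(X(\R),\Z/2\Z)$, since $2p>D$. For the class of a cycle, this component is its Borel--Haefliger class (see \cite[\S1.2, \S1.6]{BW1}). By Theorem~\ref{thm:homology}~(ii), every class is therefore congruent, modulo algebraic classes, to one that vanishes on $X(\R)$. With \eqref{eq:localisation}, this proves the first assertion.

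The variety $X_\C$ contains a $k$-plane. Indeed, for $j<k$, the $(j+1)$-planes of $X_\C$ through a given $j$-plane are cut out in $\P^{n-j-1}$ by at most $\sum_id_i^{j+1}$ equations. This $k$-plane generates $H^{2p}(X(\C),\Z(p))$. Taking norms, we get $2\Gamma\subset\Gamma_\alg$.

If $\cl(z)$ comes from~$\Gamma$, the Borel--Haefliger class of $z$ vanishes. By Ischebeck and Sch\"ulting \cite[Main Theorem~4.3]{IS}, the cycle $z$ is then rationally equivalent to a combination of subvarieties whose real points are not Zariski dense. Their resolutions have no real point, which proves the last assertion.
\end{proof}

For $0\leq j\leq k$, define $s_j:\Gamma\to\Z/2\Z$ by $s_j(\gamma)=\langle\omega^{2j}h^{k-j},\gamma\rangle$. Let $J'$ be the set consisting of $0$ and of the odd integers between $1$ and~$k$.

\begin{Step}\label{step:coordinates}
The map $(s_j)_{j\in J'}:\Gamma/2\Gamma\to(\Z/2\Z)^{J'}$ is injective, and the map $(s_j)_{j\text{ odd}}$ is surjective.
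\end{Step}

\begin{proof}
The submanifold $X(\R)$ has codimension $D\geq2k+3$ in $X(\C)$. Together with the Lefschetz hyperplane theorem, this shows that in degrees $\leq2k+1$, the ring $H^*(W,\Z/2\Z)$ agrees with $H^*_G(\P^n(\C),\Z/2\Z)$, hence with $(\Z/2\Z)[\omega,h]$.

The reduction mod~$2$ of the Bockstein map $\mathrm b:H_{i+1}(W,\Z/2\Z)\to H_i(W,\Z(k))$ is dual to the operator $\Sq^1+k\omega$. The image of this operator pairs trivially with~$\Gamma$. It sends $\omega^{2j-1}h^{k-j}$ to $(j+1)\omega^{2j}h^{k-j}$, so $s_j=0$ for even $j\geq2$. As $\Gamma/2\Gamma$ embeds into $H_{2k}(W,\Z/2\Z)$, injectivity follows. For odd $j$ and $y\in H_{2k+1}(W,\Z/2\Z)$, the same duality gives
\begin{equation}\label{eq:bockstein}
s_j(\mathrm b(y))=\langle\omega^{2j+1}h^{k-j},y\rangle.
\end{equation}
These monomials are linearly independent, whence the surjectivity.
\end{proof}

\begin{Step}\label{step:boundary}
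On the image of~$\partial$, the $s_j$ with $j<k-\ell$ vanish, and the $s_j$ with $j$ odd and $j\geq k-\ell$ take arbitrary values.
\end{Step}

\begin{proof}
Let $\Pi\subset W$ be the quotient by $G$ of the boundary of a tubular neighbourhood of $X(\R)$. It is a $\P^{D-1}(\R)$-bundle over $X(\R)$. Its mod~$2$ cohomology is free over that of $X(\R)$, with basis $1,\omega,\dots,\omega^{D-1}$. The map $\partial$ is the composition of the restriction to~$\Pi$, of Poincar\'e duality on $\Pi$ and of the push-forward to~$W$. If $k-j>\ell$, then $h^{k-j}=\eta^{k-j}(\eta+\omega)^{k-j}$ vanishes on~$\Pi$. This proves the first assertion.

The restriction map $H^*_G(X(\R),\Z/2\Z)\to H^*(\Pi,\Z/2\Z)$ is onto, and $\partial$ commutes with Bockstein maps. So the image of $\partial$ contains $\mathrm b(y)$ for every $y$ coming from $H_{2k+1}(\Pi,\Z/2\Z)$. For $k-j\leq\ell$, the restriction of $\omega^{2j+1}h^{k-j}$ to $\Pi$ has the nonzero leading term $\eta^{k-j}\omega^{k+j+1}$ in the above basis. These restrictions are therefore linearly independent, and we conclude by~\eqref{eq:bockstein}.
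\end{proof}

\begin{Step}\label{step:nonreal}
If $j+1$ is not a power of~$2$, then $s_j([f])=0$ for all~$f$. If $j+1$ is a power of $2$ and $j\leq k$, there exists $f$ such that $s_j([f])=1$ and $s_i([f])=0$ for $i\neq j$.
\end{Step}

\begin{proof}
Let $Z\subset B$ be the inverse image of a general real linear subspace of codimension $k-j$. It is smooth of dimension~$j$, and $s_j([f])=\langle\omega^{2j},[Z(\C)/G]\rangle$. The first assertion thus follows from Lemma~\ref{lem:wu} below.

For the second, let $Q$ be the anisotropic quadric of dimension~$j$, let $B=Q\times\P^{k-j}_\R$ and let $A$ be the pull-back of $\sO(1)$ from the second factor. Apply Theorem~\ref{thm:main} to the equations of $X$ on $\sV=A^{\oplus(n+1)}$. As $x$ vanishes nowhere, it defines a morphism $f:B'\to X$ with $f^*\sO(1)=A\otimes L^{\otimes2}$. Hence $f^*h$ is the class of~$A$, and the numbers $s_i([f])$ can be computed on~$B$. They vanish for $i\neq j$ for reasons of dimension, and $s_j([f])=\langle\omega^{2j},[Q(\C)/G]\rangle$. Now $Q(\C)/G$ is the Grassmannian of planes in $\R^{j+2}$, on which $\omega$ is the first Stiefel--Whitney class. By Schubert calculus, this number is the Catalan number $\frac1{j+1}\binom{2j}j$ mod~$2$. It is odd when $j+1$ is a power of~$2$.
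\end{proof}

By these four steps, the $s_j$ with $j\in J$ vanish on $\Gamma_\alg$ and define a surjection $\Gamma\to(\Z/2\Z)^J$. Moreover, $\Gamma_\alg$ contains $2\Gamma$, and its image in $(\Z/2\Z)^{J'}$ contains all the coordinate vectors indexed by $J'\setminus J$. Hence $\Gamma/\Gamma_\alg\simeq(\Z/2\Z)^J$, and Theorem~\ref{thm:ihc} is proved.\qed

\medskip
It remains to justify the relation used in Step~\ref{step:nonreal}. It belongs to the Wu relations studied in \cite{BW4}; we include a proof.

\begin{lem}\label{lem:wu}
Let $Z$ be a smooth projective variety of dimension $j$ over $\R$ with $Z(\R)=\emptyset$. If $j+1$ is not a power of~$2$, then $\langle\omega^{2j},[Z(\C)/G]\rangle=0$.
\end{lem}

\begin{proof}
We argue by induction on~$j$. Let $q$ be the largest power of $2$ dividing $j+1$, so that $j+1\geq3q$. The total Stiefel--Whitney class of $Z(\C)/G$ is $w=\sum_ic_i(1+\omega)^{j-i}$, where the $c_i$ are the equivariant Chern classes of $Z$ mod~$2$ (see \cite{Kah}). By Wu's formula, $\Sq(\omega^{2j-q})\,w^{-1}$ vanishes on the fundamental class. This reads
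\[
\Big\langle\binom{j-q}{q}\omega^{2j}+\sum_{1\leq i\leq q/2}z_i\,\omega^{2(j-i)},[Z(\C)/G]\Big\rangle=0,
\]
where $z_i$ is the class of an algebraic cycle of codimension~$i$. The binomial coefficient is odd, since $j-q\equiv-1\bmod2q$. For $1\leq i\leq q/2$, the integer $j-i+1$ exceeds $q$ and is not a multiple of~$q$, so it is not a power of~$2$. The induction hypothesis, applied to resolutions of the components of~$z_i$, shows that the other terms vanish.
\end{proof}

\end{document}
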